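# Serre's question on exceptional motivic Galois groups, without the standard conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct Chow motives over $\mathbb Q$, with rational coefficients, whose motivic Galois groups in Grothendieck's sense are of type $G_2$, $F_4$, $E_7$ and $E_8$. No conjecture is assumed. For all tensor constructions on these motives we prove the Tate conjecture and the equality of homological and numerical equivalence. A separate argument gives $E_6$ over a number field.

## 1. Introduction

Let $M$ be a Grothendieck motive over a field $k\subset\mathbb C$, so that correspondences are algebraic cycles modulo homological equivalence. Assume that its cohomology lies in even degree. Let $\langle M\rangle$ be the full subcategory generated by $M$ under sums, tensor products, duals and direct summands.

Suppose that homological and numerical equivalence agree on $\langle M\rangle$. Then $\langle M\rangle$ is a semisimple Tannakian category, with Betti cohomology as fibre functor. Its group $G_M$ is the *motivic Galois group in Grothendieck's sense*. It is the stabilizer of the classes of algebraic cycles in the tensor constructions on $H(M)$.

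Assuming the standard conjectures, Serre asked whether $G_M$ can be of type $G_2$ or $E_8$ [Se1, 8.8].

### Previous results

The known answers either assume the standard conjectures or replace $G_M$ by a group that is a priori smaller: the $\ell$-adic monodromy group, the Mumford–Tate group, or André's group for motivated cycles [An].

* Dettweiler and Reiter [DR] realized $G_2$ for motivated cycles, for rational parameters outside a thin set. They obtain Grothendieck motives of type $G_2$ only under the standard conjectures.
* Yun [Y1] realized $G_2$ and $E_8$ as $\ell$-adic groups over $\mathbb Q$, and $E_7$ over $\mathbb Q(i)$ with coefficients in $\mathbb Q(i)$. See Patrikis [Pa] for the associated motives for motivated cycles.
* For $F_4$, Yun announced the $\ell$-adic result [Y2, §1.2]. An $F_4$-local system of geometric origin follows from Guralnick–Lübeck–Yu [GLY] and Færgeman [Fa].
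* For $E_6$, the $\ell$-adic result is due to Boxer et al. [B+]. Krämer, Litt and Maculan [KLM] constructed families with monodromy $E_6$. Their §1.2 surveys the subject as of 2026.

Such results bound $G_M$ from below. To bound it from above one must construct algebraic cycles, for instance one representing the $G_2$-invariant trilinear form. To my knowledge this has not been done.

### New results

Let $\hat G$ be the split adjoint group of type $G_2$, $F_4$, $E_7$ or $E_8$. Let $V$ be its irreducible representation of dimension $7$, $26$, $133$ or $248$ respectively. For every field $k$ of characteristic zero and every $s\in k\setminus\{0,1\}$, we construct in §5 a Chow motive $M_s$ over $k$ with $\mathbb Q$-coefficients.

**Theorem A.** *Fix a prime $\ell$ and an integer $d\ge1$. For all but finitely many algebraic numbers $s$ of degree at most $d$, some quadratic twist $M$ of $M_s$ over $k=\mathbb Q(s)$ has the following properties.*

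1. *The cohomology of $M$ lies in degree $0$. There is an isomorphism $H_\ell(M)\otimes\overline{\mathbb Q}_\ell\cong V$ under which the Zariski closure of the Galois image is $\hat G$.*
2. *The Tate conjecture holds for every object of $\langle M\rangle$, over every finite extension of $k$.*
3. *Homological and numerical equivalence agree on $\langle M\rangle$, and $G_M$ is a $\mathbb Q$-form of $\hat G$.*

*The rational values of $s$ give infinitely many isomorphism classes over $\overline{\mathbb Q}$. Moreover, for all but countably many $s\in\mathbb C$, the Hodge conjecture holds for all tensor powers of $M_s$.*

This answers both cases of Serre's question unconditionally.

**Theorem B.** *There is a Grothendieck motive $M$ over a number field, with cyclotomic coefficients, such that homological and numerical equivalence agree on $\langle M\rangle$ and $G_M$ is simply connected of type $E_6$.*

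Thus all five exceptional types occur. Theorem B is a short complement to [KLM] and [Kr].

For Theorem A we use Yun's moduli stack, but with motivic sheaves and the motivic Satake equivalence of Richarz and Scholbach. Composition of Hecke functors then decomposes the tensor powers of $M_s$, and this produces the cycles. In type $F_4$ we add a Steinberg condition and compute the monodromy. The finiteness of the exceptional set is an application of Cadoret–Tamagawa [CT].

In type $G_2$ the underlying local system is that of [DR], by [Y2, §6]. We do not claim an algebraic isomorphism between our motives and theirs.

## 2. Motivic sheaves

For a scheme $Z$ of finite type over a field $k$ of characteristic zero, let $D(Z)$ be the category of constructible Beilinson motives with coefficients in a number field $\Lambda$. Write $\Gamma_c(Z,-)$ for $!$-pushforward to $\operatorname{Spec}k$. We use the following facts.

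**(M1)** [CD1, CD2] These categories have the six operations and satisfy étale descent. The $\ell$-adic realization commutes with the operations. An object is zero if all its geometric stalks are zero. The category $D(k)$ is rigid.

**(M2)** [Bo] They carry bounded weight structures. The objects $\Lambda(n)[2n]$ on a smooth scheme have weight $0$, and $[1]$ raises weights by one. The functors $f^*$ and $f_!$ preserve weights $\le w$. Duality on $D(k)$ negates weights. The objects of weight $0$ in $D(k)$ form the category of Chow motives.

**(M3)** [RS1, §2], [Kh, Appendix A] By smooth descent, $D$ extends to algebraic stacks locally of finite type, with base change, the projection formula and localization. We use $f_!$ only for schematic morphisms, and realization only on schemes.

Let $G$ be the split simply connected group over $\mathbb Q$ dual to $\hat G$, and let $r$ be its rank. We apply [RS2, Theorems B–D] to $G_{\rm ad}$ and restrict to the neutral component $\mathrm{Gr}_G$ of its affine Grassmannian. This gives:

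**(S)** There is a fully faithful monoidal functor $W\mapsto I_W$ from $\operatorname{Rep}_{\mathbb Q}\hat G$ to $L^+G_{\rm ad}$-equivariant stratified Tate motives on $\mathrm{Gr}_G$, with convolution as product. It is defined over $\mathbb Z$. On each fibre of characteristic $\ne\ell$, the realization of $I_W$ is the usual Satake perverse sheaf, normalized to weight $0$.

All spherical orbits in $\mathrm{Gr}_G$ have even dimension, so no half twists occur. Over $\mathbb Q$, the motive $I_W$ has weights $\le0$. Indeed, by the pointwise purity of the Satake sheaves, its restriction to each Iwahori cell is an iterated extension of objects $\mathbb Q(-a)[-2a]$.

**Lemma 2.1.** *Let $F$ be a motive on a stack, $y$ a point over an algebraically closed field $\Omega$, and $\eta:\mathbb G_m\to\operatorname{Aut}(y)$ a homomorphism. Then $\eta(-1)$ acts trivially on the stalk $F_y$.*

*Proof.* The action of $\eta$ is a morphism $M(\mathbb G_m)\otimes F_y\to F_y$, where $M(\mathbb G_m)$ is the homological motive. The points $1$ and $-1$ define the same element of
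$$\operatorname{Hom}(\Lambda,M(\mathbb G_m))=\Lambda\oplus(\Omega^\times\otimes\Lambda).\qquad∎$$

## 3. The moduli stack

The objects in this section are those of [Y1]. We include proofs because we also need type $F_4$.

### 3.1. A double cover

Fix a split maximal torus $T_0\subset G$ and a system of positive roots. Put $\theta=\operatorname{Ad}\rho^\vee(-1)$ and $K=G^\theta$. Then $\theta$ is a split involution, so it has trace $-r$ on $\mathfrak g$. The group $K$ is connected with fundamental group of order $2$ [Y1, §2]. Let $\tilde K\to K$ be its simply connected cover, with kernel $\{1,\varepsilon\}$.

Let $\kappa$ be the Weyl-invariant quadratic form on the coroot lattice with $\kappa(\beta^\vee)=1$ for long roots $\beta$. Its polar form satisfies $(\beta^\vee,x)=\kappa(\beta^\vee)\langle\beta,x\rangle$. The value $\kappa(\beta^\vee)$ is even exactly when $G=F_4$ and $\beta$ is short.

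The character $\eta\mapsto(-1)^{(\eta,\rho^\vee)}$ of $X_*(T_0)$ is nontrivial. It kills the coroots of $K$, since the roots of $K$ are those of even height. Hence
$$\eta\in X_*(T_0)\text{ lifts to }\tilde K\iff(\eta,\rho^\vee)\text{ is even}.\tag{1}$$

For a $\theta$-stable maximal torus, call a $\theta$-fixed root *compact* or *noncompact* according as $\theta$ acts on its root space by $+1$ or $-1$.

**Lemma 3.1.** *Over an algebraically closed field of characteristic zero, let $T'$ be a $\theta$-stable maximal torus of $G$, and put $S=(T'^{\theta})^0$.*

*(a) For a noncompact root $\beta$, the cocharacter $\beta^\vee$ lifts to $\tilde K$ if and only if $\kappa(\beta^\vee)$ is even.*

*(b) If $S\ne1$ and all its cocharacters lift, then $G=F_4$ and $\theta$ acts on $T'$ as $-s_\gamma$ for a short root $\gamma$.*

*Proof.* (a) The cocharacter $\beta^\vee$ is $K$-conjugate to a coroot $\beta_0^\vee$ of $T_0$ of the same length. By (1), it lifts if and only if $\kappa(\beta_0^\vee)\operatorname{ht}(\beta_0)$ is even. If $\kappa(\beta^\vee)$ is odd, the weight-$2$ space of $\beta^\vee$ in $\mathfrak g$ is exactly $\mathfrak g_\beta$. Then $\theta$ acts by $-1$ on $\mathfrak g_{\beta_0}$, so $\operatorname{ht}(\beta_0)$ is odd.

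(b) Let $n_+$ and $n_-$ be the numbers of compact and noncompact roots. The trace of $\theta$ on $\mathfrak g$ is $(2\dim S-r)+n_+-n_-$. Therefore
$$n_--n_+=2\dim S>0.$$
So there is a noncompact root $\gamma$. By (a), $G=F_4$ and all noncompact roots are short.

A noncompact root $\gamma'\ne\pm\gamma$ pairs with $\gamma^\vee$ to $1$, $0$ or $-1$. Send it to $\gamma'-\gamma$ in the first case and to $\gamma'+\gamma$ otherwise. The image is a compact root; in the orthogonal case this uses that orthogonal short roots of $F_4$ sum to a root. The images pair with $\gamma^\vee$ to $-1$, $2$ and $1$ respectively, so the map is injective. Hence $n_--2\le n_+$, and $\dim S=1$. ∎

The Borel subgroups $B$ with $\theta(B)$ opposite to $B$ form the open $K$-orbit in the flag variety. Choose one defined over $\mathbb Q$. Then $T=B\cap\theta(B)$ is a split maximal torus inverted by $\theta$, and $A=K\cap B$ equals $T[2]$. Let $\tilde A$ and $\tilde Z$ be the preimages in $\tilde K$ of $A$ and of the centre of $G$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots of $(B,T)$, and let $\alpha_0$ be minus the highest root.

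Work over $\overline{\mathbb Q}$ for the rest of §3.1. For a root $\alpha$ of $T$, identify its $\mathrm{SL}_2$ so that $\theta$ is inverse transpose. The subgroup $S_\alpha=\mathrm{SO}_2\subset K$ contains $\alpha^\vee(-1)$. By Lemma 3.1(a), applied to the torus $S_\alpha\cdot(\ker\alpha)^0$,
$$S_\alpha\text{ lifts to }\tilde K\iff\kappa(\alpha^\vee)\text{ is even}.\tag{2}$$
For the short simple roots $\alpha_3,\alpha_4$ of $F_4$, let $m_3,m_4\in\tilde A$ be the images of $-1$ under these unique lifts.

Call an irreducible representation $\chi$ of $\tilde A$ *admissible* if $\varepsilon$ acts by $-1$ and, in type $F_4$, so do $m_3$ and $m_4$.

**Lemma 3.2.** *There is exactly one admissible representation in types $G_2,F_4,E_8$. In type $E_7$ there are two, distinguished by their characters on $\tilde Z\cong\mathbb Z/4$.*

*Proof.* Squaring in $\tilde A$ defines a quadratic form on $A=X_*(T)/2$. By (2), it agrees with $(-1)^\kappa$ on all coroots. These include the sums of simple coroots along paths in the Dynkin tree, so the two forms are equal.

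The centre of $\tilde A$ is therefore the preimage of the radical of $(\ ,\ )$ modulo $2$. This radical is zero for $G_2$ and $E_8$. For $E_7$ it is the centre of $G$, on whose generator $\kappa$ is odd. For $F_4$ it is spanned by $\alpha_3^\vee$ and $\alpha_4^\vee$. By the Stone–von Neumann theorem, each central character nontrivial on $\varepsilon$ belongs to exactly one irreducible representation. ∎

### 3.2. Bundles

Let $C=\mathbb P^1_z\to\mathbb P^1_t$ be the cover $t=z^2$. Let $\mathcal G$ be the group scheme on $\mathbb P^1_t$ whose local sections are the $G$-valued functions on $C$ with $g(-z)=\theta(g(z))$. Conjugation by $\rho^\vee(z)^{-1}$ identifies $\mathcal G$ with $G$ over $\mathbb G_m$. At $0$ and $\infty$ it gives the parahoric groups of type $\rho^\vee/2$ used in [Y1].

Let $\mathfrak B$ classify $\mathcal G$-torsors with the following extra data:

* a $B$-reduction at $t=1$;
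* a lift to $\tilde K$ of the $K$-torsor obtained by evaluation at $z=0$.

This is Yun's stack $\mathrm{Bun}$. Trivial torsors form an open substack, since $H^1(C,\mathcal O)=0$. So the trivial object $b$, with the reduction $B$, defines an open immersion
$$j:[\mathrm{pt}/\tilde A]\hookrightarrow\mathfrak B.$$
We call its complement the *boundary*.

For $0\le i\le r$, enlarging the Iwahori subgroup at $1$ to the $i$-th minimal parahoric gives a $\mathbb P^1$-bundle $\pi_i:\mathfrak B\to\mathfrak B_i$. For a point $y$ of any of these stacks, let $\operatorname{ad}(y)$ be its sheaf of infinitesimal automorphisms on $\mathbb P^1_t$. Thus $H^0(\operatorname{ad}y)=\operatorname{Lie}\operatorname{Aut}(y)$.

The group $\tilde Z$ acts by automorphisms on all objects of these stacks, and hence on all motives on them. A motive is *odd* if $\varepsilon$ acts on it by $-1$.

**Lemma 3.3.** *Let $y$ be a geometric point of the boundary. Then at least one of the following holds.*

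*(a) Every odd motive has zero stalk at $y$.*

*(b) $G=F_4$, and there is a nontrivial cocharacter $\eta$ of $\operatorname{Aut}(y)$ with no positive weight on $H^1(\operatorname{ad}y)$.*

For $G\ne F_4$ this is the geometric content of Yun's cleanness theorem.

*Proof.* The point $y$ gives a $G$-bundle $\mathcal E$ on $C$, a $\theta$-semilinear involution $\sigma$ covering $z\mapsto-z$, and Borel reductions at $z=\pm1$ exchanged by $\sigma$.

The automorphism group of $\mathcal E$ with these two reductions is solvable. By the Birkhoff decomposition it has rank $r$. It therefore has a $\sigma$-stable maximal torus $T'$ of rank $r$ [St, §7]. Write $w$ for the action of $\sigma$ on $T'$, and put $S=(T'^w)^0$. We have
$$\operatorname{ad}\mathcal E=(\operatorname{Lie}T'\otimes\mathcal O)\oplus\bigoplus_\alpha\mathcal O(\langle\alpha,\lambda\rangle)$$
for a cocharacter $\lambda$ with $w\lambda=\lambda$. Evaluation at $z=0$ identifies $(T',w)$ with a $\theta$-stable maximal torus of $G$.

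If $S=1$, then $w=-1$ and $\lambda=0$. The equivariant bundle is then trivial and the two Borel subgroups are opposite, so $y\cong b$. Hence $S\ne1$.

If a cocharacter of $S$ does not lift to $\tilde K$, its square lifts to a cocharacter of $\operatorname{Aut}(y)$ taking $-1$ to $\varepsilon$. Then (a) holds by Lemma 2.1.

Otherwise $S$ lifts to $\operatorname{Aut}(y)$, and Lemma 3.1 gives $G=F_4$ and $w=-s_\gamma$. Define positive roots by the reduction at $z=1$, and take $\gamma>0$. Let $\mathcal A\subset\operatorname{ad}\mathcal E$ be the subsheaf preserving both reductions, so that $H^1(\operatorname{ad}y)=H^1(C,\mathcal A)^\sigma$. The $\alpha$-component of $\mathcal A$ has degree
$$\langle\alpha,\lambda\rangle-\mathbf 1_{\alpha<0}-\mathbf 1_{w\alpha<0}.$$
It suffices to choose $\eta$ so that this degree is at least $-1$ whenever $\langle\alpha,\eta\rangle>0$.

If $\lambda\ne0$, take $\eta=\lambda$. If $\lambda=0$, take $\eta=\gamma^\vee$. In that case $\alpha+w\alpha=\langle\alpha,\eta\rangle\gamma$, so $\alpha$ and $w\alpha$ are not both negative when $\langle\alpha,\eta\rangle>0$. ∎

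## 4. The automorphic category

Choose a number field $k_0$ over which $\tilde A$ is constant. Choose $\Lambda$ to be a splitting field for this finite group. In this section the base field $k$ contains $k_0$.

Let $\mathcal C\subset D(\mathfrak B)$ consist of the odd motives $F$ which vanish outside a quasi-compact open substack and satisfy the *Steinberg condition*
$$\pi_{i!}F=0\qquad(0\le i\le r).$$
Regard a representation $\chi$ of $\tilde A$ as an Artin motive on $[\mathrm{pt}/\tilde A]$, and put $F_\chi=j_!\chi$.

**Proposition 4.1.** *The objects of $\mathcal C$ are exactly the sums $\bigoplus_\chi F_\chi\otimes P_\chi$, with $\chi$ admissible and $P_\chi\in D(k)$. Each functor $P\mapsto F_\chi\otimes P$ is fully faithful.*

*Proof. Step 1: objects of $\mathcal C$ vanish on the boundary.* Suppose $F\in\mathcal C$ has nonzero stalk at a geometric boundary point $y$. Extend the base field so that it is algebraically closed and $y$ is rational. Take $\eta$ as in Lemma 3.3(b).

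Through the reduction at $1$, we regard $\eta$ as a nonzero cocharacter of $T$. The roots $\alpha_0,\dots,\alpha_r$ span and satisfy a relation with positive coefficients. So $\langle\alpha_i,\eta\rangle<0$ for some $i$. Put $y_i=\pi_i(y)$. There is an exact sequence
$$0\to\operatorname{ad}(y)\to\operatorname{ad}(y_i)\to\tau\to0,$$
where $\tau$, supported at $1$, is the tangent line at $y$ to the fibre of $\pi_i$. Its $\eta$-weight is $-\langle\alpha_i,\eta\rangle>0$.

That weight does not occur in $H^1(\operatorname{ad}y)$. Hence some $\xi\in\operatorname{Lie}\operatorname{Aut}(y_i)$ of positive weight has nonzero image in $\tau$. Having nonzero weight, $\xi$ is nilpotent. It generates a subgroup $\mathbb G_a\subset\operatorname{Aut}(y_i)$ which moves $y$.

The fibre is therefore the union of the orbit $\mathbb G_a\cdot y\cong\mathbb A^1$ and one fixed point $y'$. The motive $F$ is constant on the orbit. Localization and $\pi_{i!}F=0$ give
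$$F_{y'}\cong\Gamma_c(\mathbb A^1,F_y)[1]=F_y(-1)[-1].$$
The point $y'$ has infinite automorphism group, so it is again in the boundary. Repeating the argument, $F_y(-n)[-n]$ is a stalk of $F$ for every $n\ge0$.

Since $F$ is constructible with quasi-compact support, all its stalks have weights at most some fixed $w_0$. Thus $F_y$ has weights $\le w_0-n$ for every $n$. Hence $F_y=0$, a contradiction.

*Step 2: the Steinberg condition for $j_!L$, with $L$ odd.* The only geometric point at which $\pi_{i!}j_!L$ can be nonzero is $b_i=\pi_i(b)$.

For $i\ge1$, let $S_i$ be the group $S_{\alpha_i}$ of constant sections of $\mathcal G$. For $i=0$, use the $\mathrm{SL}_2$ of the highest root, with $B$ upper triangular, and put
$$S_0=\left\{\begin{pmatrix}a&cv\\-c/v&a\end{pmatrix}:a^2+c^2=1\right\},\qquad v=\frac{1+z}{1-z}.$$
Since $v(-z)=v(z)^{-1}$, these matrices satisfy $g(-z)=\theta(g(z))$. At $z=1$ they lie in the $0$-th minimal parahoric, and they lie in the Iwahori subgroup only when $c=0$. Evaluation at $z=0$ maps $S_0$ isomorphically onto $S_{\alpha_0}$.

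For every $i$, then, the torus $S_i$ acts on the fibre $\pi_i^{-1}(b_i)$, and $b$ has stabilizer $\{\pm1\}$. The two fixed points lie in the boundary.

If $\kappa(\alpha_i^\vee)$ is odd, then (2) and Lemma 2.1 show that the odd motive $\pi_{i!}j_!L$ vanishes at $b_i$. Otherwise $G=F_4$, $i\in\{3,4\}$, and $S_i$ lifts to $\operatorname{Aut}(b_i)$. The stalk is then
$$\bigl(\Gamma_c(S_i,\Lambda)\otimes L_b\bigr)^{\{\pm1\}}=\Gamma_c(\mathbb G_m,\Lambda)\otimes L_b^{m_i},$$
because translation by $-1$ acts trivially on $\Gamma_c(\mathbb G_m,\Lambda)$. This vanishes exactly when $m_i$ acts on $L_b$ by $-1$.

Finally, $j_!$ is fully faithful, and $D([\mathrm{pt}/\tilde A])$ is the direct sum of copies of $D(k)$ indexed by the irreducible representations of $\tilde A$. The proposition follows. ∎

Put $X=\mathbb P^1\setminus\{0,1,\infty\}$ and let $s\in X(k)$. The Hecke stack $\mathrm{Hk}_s$ classifies two objects of $\mathfrak B$ together with an isomorphism away from $s$ respecting the extra data. It has projections $h_1,h_2$ to $\mathfrak B$, and a relative position map $\operatorname{inv}$ to $L^+G_{\rm ad}\backslash LG_{\rm ad}/L^+G_{\rm ad}$. Define
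$$\mathsf T_W(F)=h_{1!}(h_2^*F\otimes\operatorname{inv}^*I_W).$$
On the support of $\operatorname{inv}^*I_W$, both projections are schematic and proper.

The composition map $\mathrm{Hk}_s\times_{\mathfrak B}\mathrm{Hk}_s\to\mathrm{Hk}_s$ is a base change of the local convolution map, and likewise for triple composites. So base change, the projection formula and (S) give the usual monoidal action. That is, there are natural, associative and unital isomorphisms
$$\mathsf T_W\mathsf T_{W'}\cong\mathsf T_{W\otimes W'}.\tag{3}$$
Also $\mathsf T_W(F\otimes P)\cong\mathsf T_W(F)\otimes P$, naturally in $P\in D(k)$. We need no compatibility with commutativity constraints.

**Proposition 4.2.** *For admissible $\chi$, there are motives $M_\chi(W)\in D(k)$, additive in $W$, with $\mathsf T_WF_\chi\cong F_\chi\otimes M_\chi(W)$. They satisfy*
$$M_\chi(\mathbf 1)\cong\mathbf 1,\qquad M_\chi(W\otimes W')\cong M_\chi(W)\otimes M_\chi(W'),\qquad M_\chi(V)^\vee\cong M_\chi(V).$$

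*Proof.* The functor $\mathsf T_W$ preserves quasi-compact support. It preserves the character of $\tilde Z$, since $h_1,h_2$ respect the action of $\tilde Z$ and $\operatorname{inv}$ kills it. Since $s\ne1$, the stack $\mathrm{Hk}_s$ is the base change of the Hecke stack of $\mathfrak B_i$ along either projection. So the Hecke functors commute with $\pi_{i!}$.

Thus $\mathsf T_WF_\chi$ lies in $\mathcal C$ and has the same $\tilde Z$-character as $F_\chi$. Proposition 4.1 and Lemma 3.2 give $M_\chi(W)$, and (3) gives multiplicativity.

The representation $V$ is self-dual, and the action is monoidal. Hence $\mathsf T_V$ is adjoint to itself. Naturally in $P\in D(k)$, we get
$$\operatorname{Hom}(M_\chi(V)\otimes P,\mathbf 1)=\operatorname{Hom}(\mathsf T_V(F_\chi\otimes P),F_\chi)=\operatorname{Hom}(F_\chi\otimes P,\mathsf T_VF_\chi)=\operatorname{Hom}(P,M_\chi(V)).$$
Yoneda's lemma gives the self-duality. ∎

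This section also holds for constructible $\overline{\mathbb Q}_\ell$-complexes. Lemma 2.1 then follows from connectedness of $\mathbb G_m$, and in Step 1 one bounds cohomological degrees instead of weights.

## 5. The Chow motives $M_s$

Now let $k$ be any field of characteristic zero, let $s\in X(k)$, and use $\mathbb Q$-coefficients.

The fibre of $(h_1,h_2)$ over $(b,b)$ is the ind-group of pairs $(g,\tilde g)$, where
$$g:C\setminus\{z^2=s\}\to G,\qquad g(-z)=\theta(g(z)),\qquad g(1)\in B,$$
and $\tilde g\in\tilde K$ lifts $g(0)$. It is ind-affine. Let $Y_s$ be the preimage in it of the Schubert variety supporting $I_V$. Then $Y_s$ is étale and of finite type over that variety. It is closed in the ind-group, hence affine. Put
$$N_s=\Gamma_c(Y_s,I_V)=b^*\mathsf T_V(b_!\mathbb Q).$$

The group $\tilde A$ acts on $N_s$ by translation on either side. Let $e$ be the idempotent $\frac12(1-\varepsilon)$, multiplied in type $F_4$ by $\frac14(1-m_3)(1-m_4)$. Let it act on the $h_2$ side.

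The group $A'=T_{\rm ad}[2]$ commutes with $\theta$ and normalizes $B$. It acts by conjugation on $K$, on $\tilde K$ and on $Y_s$. It acts on $N_s$ because $I_V$ is $L^+G_{\rm ad}$-equivariant.

The projector onto $A'$-invariants commutes with $e$. Their product is Galois-invariant, so it descends to $k$. **Define $M_s\in D(k)$ to be its image.**

Put $a_n=\dim(V^{\otimes n})^{\hat G}$.

**Theorem 5.1.** *For every $s$, the object $M_s$ is a Chow motive with cohomology in degree $0$. After extending the base field to $kk_0$ and the coefficients to $\Lambda$, it is self-dual, and $M_s^{\otimes n}$ has $\mathbf 1^{\oplus a_n}$ as a direct summand for every $n$.*

*Proof.* After these extensions, $b_!\Lambda$ is $j_!$ of the regular representation. Proposition 4.2 gives
$$eN_s\cong\bigoplus_{\chi\text{ admissible}}\chi^\vee\otimes\chi\otimes M_\chi(V).$$
By Schur's lemma, the invariants under conjugation by $A$ are $\bigoplus_\chi M_\chi(V)$. Outside type $E_7$ we have $A'=A$, and there is a single summand.

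In type $E_7$ we have $\tilde K=\mathrm{SL}_8$, and the image of $A$ has index $2$ in $A'$. An element of $A'$ outside this image is not in the image of $K$, since $K\cap T=A$. The centralizer of $K$ in $G_{\rm ad}$ lies in the image of $T_0\subset K$. So this element acts on $\mathrm{SL}_8$ by an outer automorphism. It therefore inverts $\tilde Z$ and exchanges the two summands.

In all cases, then, $M_s$ becomes isomorphic to $M_\chi(V)$. Proposition 4.2 gives the self-duality. It also gives $M_\chi(V)^{\otimes n}\cong M_\chi(V^{\otimes n})$, which has $\mathbf 1^{\oplus a_n}$ as a summand.

By (M2), $N_s$ has weights $\le0$, and hence so does $M_\chi(V)$. Being self-dual, $M_\chi(V)$ has weight $0$. The motive $M_s$ is a summand of the object obtained from $M_\chi(V)$ by finite pushforward to $k$ and restriction of coefficients. So $M_s$ has weight $0$ and is a Chow motive.

Finally, the realization of $N_s$ is the compactly supported cohomology of a perverse sheaf on an affine variety. By Artin vanishing it lies in degrees $\ge0$. Self-duality forces the realization of $M_s$ into degree $0$. ∎

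## 6. Monodromy

Perform the construction of §5 with $\mathbb Q_\ell$-sheaves, letting $s$ vary in $X$. This gives a constructible complex $E$ on $X_{\mathbb Q}$ whose stalk at $s$ is $H_\ell(M_s)$. By Theorem 5.1 it is a sheaf.

Apply Theorem 5.1 at the generic point of $X$ and spread out. On some dense open $X'\subset X$, the sheaf $E$ is then a direct summand of $R^{2m}f_*\mathbb Q_\ell(m)$ for a smooth projective morphism $f$. In particular $E|_{X'}$ is lisse and pure of weight $0$. Its connected geometric monodromy group is semisimple [D1, 4.2.9].

**Proposition 6.1.** *A geometric fibre of $E|_{X'}\otimes\overline{\mathbb Q}_\ell$ can be identified with $V$ in such a way that the geometric monodromy group contains $\hat G$.*

*Proof for $G_2,E_7,E_8$.* Yun proves that $F_\chi$ is a Hecke eigensheaf whose eigenvalue is a $\hat G$-local system on $X$ with Zariski dense geometric monodromy [Y1, Theorem 4.2 and Main Theorem]. By the proof of Theorem 5.1, $E$ is geometrically the local system attached to this eigenvalue and to $V$.

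*Proof for $F_4$.* Write $F=F_\chi$. We reduce modulo a large prime.

*Step 1: a cusp form.* Let $s$ vary in the Hecke functor. By the $\ell$-adic form of §4, the complex $\mathsf T_WF$ on $\mathfrak B\times X$ vanishes on the boundary and is $\chi$-isotypic elsewhere. So it has the form $F\boxtimes E_W$, and $E_V=E$.

These complexes are constructible with quasi-compact support, and their formation commutes with base change. Hence, for the four fundamental representations $W$, the same statements hold over a ring $\mathcal O_{k_0}[1/N]$. So do the equations $\pi_{i!}F=0$. Enlarging $N$, we may assume that $E$ is lisse and pure of weight $0$ on a model of $X'$ with nonempty fibres. Choose a residue field $\mathbb F_q$ of large characteristic.

After trivializing the $K$-torsor at $0$, the Frobenius traces of $F$ define a nonzero compactly supported function $\phi$ on $G(\mathbb F_q(t))\backslash G(\mathbb A)$. It has three properties.

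* It is a spherical Hecke eigenfunction at each closed point $x$ of $X$. Indeed, the Hecke functor at $x$ is geometrically the composite of those at the points above $x$.
* At $1$, the Iwahori–Hecke algebra acts on it by the Steinberg character, since $\pi_{i!}F=0$ for all $i$.
* At $0$, the parahoric acts on it by the quadratic character of $K(\mathbb F_q)$ defined by $\tilde K$.

A compactly supported Hecke eigenfunction is cuspidal; compare [La, §8]. Indeed, its constant term along a maximal parabolic has support bounded in one direction of the degree. That constant term is also finite under translation by the centre of the Levi subgroup at $x$, so it vanishes.

Choose a cuspidal representation $\Pi$ in which $\phi$ has a nonzero component. V. Lafforgue [La] attaches to $\Pi$ a semisimple parameter
$$\varphi:\pi_1(X_{\mathbb F_q})\to\hat G(\overline{\mathbb Q}_\ell)$$
matching its Satake parameters.

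*Step 2: the local monodromy of $E$ at $1$.* We use nearby cycles, as in [Y1, §5]. The Hecke stack extends over $s=1$ as a twisted form of Gaitsgory's degeneration of $\mathrm{Gr}_G$ to the affine flag variety. Nearby cycles commute with smooth pullback, external products and proper pushforward. So the nearby cycles of $\mathsf T_VF$ at $1$ are the convolution of $F$ with Gaitsgory's central sheaf $Z_V$.

By [Ga, Theorems 1 and 2], inertia acts unipotently on $Z_V$. Moreover, its trace function is the central element of the Iwahori–Hecke algebra corresponding to the character of $V$. On the Steinberg character this element takes the value $\operatorname{tr}(\rho(q),V)$, where the half-sum $\rho$ of the positive roots of $G$ is viewed as a cocharacter of $\hat G$.

This applies over every finite extension of $\mathbb F_q$. Under the principal $\mathrm{SL}_2$ we have $V=\operatorname{Sym}^{16}\oplus\operatorname{Sym}^8$. So $E$ has rank $26$, and the Frobenius eigenvalues on its nearby cycles are
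$$q^a\ (-8\le a\le8)\qquad\text{and}\qquad q^a\ (-4\le a\le4).$$
By purity and [D3, 1.8.4], the local monodromy has Jordan blocks of sizes $17$ and $9$.

Purity also makes $E$ geometrically semisimple [D3, 3.4.1]. Thus $E=\bigoplus_aE_a$ on $X'_{\mathbb F_q}$, with geometrically irreducible summands. There is either one summand, or two of ranks $17$ and $9$.

*Step 3: $E\cong V\circ\varphi$.* We must compute the Hecke eigenvalue at closed points of every degree.

Over the space of $n$ distinct ordered points of $X'$, simultaneous modification takes $F$ to $F\boxtimes E^{(n)}$, where $E^{(n)}$ is equivariant for the symmetric group. Performing the modifications in order identifies $E^{(n)}$ with $E^{\boxtimes n}$.

For $n=2$, the transposition acts as the usual flip composed with an automorphism $R$ of $E\boxtimes E$. For general $n$, an adjacent transposition acts by the same operator on the two corresponding factors, because it comes from commuting those two Hecke functors. By Schur's lemma, $R$ is a scalar on each $E_a\boxtimes E_b$. Its value $r_a$ on $E_a\boxtimes E_a$ satisfies $r_a^2=1$.

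Let $x$ be a closed point of $X'$ of degree $n$. The Hecke eigenvalue for $V$ at $x$ is the trace on $E^{(n)}$ of Frobenius composed with an $n$-cycle. Only the summands $E_a^{\boxtimes n}$ contribute to this trace. The cycle is a product of $n-1$ adjacent transpositions, so
$$\operatorname{tr}(\varphi(\mathrm{Fr}_x),V)=\sum_ar_a^{\,n-1}\operatorname{tr}(\mathrm{Fr}_x,E_a).$$
By Chebotarev's theorem, $V\circ\varphi$ has the character of the virtual representation $\sum_ar_a[E_a\otimes r_a^{\deg}]$. These irreducible representations are distinct, and multiplicities are nonnegative. Hence every $r_a$ is $1$, and $V\circ\varphi\cong E$.

*Step 4: the image of $\varphi$.* Its Zariski closure $H$ is reductive. By Steps 2 and 3, $H$ contains a unipotent element with Jordan blocks $17$ and $9$ on $V$, that is, a regular unipotent element. By Dynkin's classification (see [SS]), $H^0$ is either $F_4$ or a principal $\mathrm{PGL}_2$. The latter is its own normalizer.

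By (1), the quadratic character at $0$ restricts on $T_0(\mathbb F_q)$ to the character corresponding to the involution
$$\iota\in\operatorname{Hom}(X_*(T_0),\overline{\mathbb Q}_\ell^\times)\subset\hat G,\qquad\iota(\eta)=(-1)^{(\eta,\rho^\vee)}.$$
So $\Pi_0$ is a subquotient of a principal series with this inertial character [Ro]. The semisimple local parameters of Genestier and Lafforgue are compatible with parabolic induction, class field theory and the global parameter [GL, Théorème 0.1]. Hence the semisimple part of some element of $H$ is conjugate to $\iota$.

The centralizer of $\iota$ has dimension at least $4+24=28$, since $\iota(\beta^\vee)=1$ for each of the $24$ short roots $\beta$. An involution in a principal $\mathrm{PGL}_2$ has centralizer of dimension $24$. Therefore $H=F_4$.

The geometric monodromy group over $\overline{\mathbb F}_q$ is a nontrivial normal subgroup of $H$, so it is also $F_4$. Geometric monodromy can only shrink under specialization [Ka, 8.18.2]. This gives the assertion in characteristic zero. ∎

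## 7. Proof of Theorem A

We use the following theorem of Cadoret and Tamagawa [CT]. Consider an $\ell$-adic local system on a curve over a number field, whose geometric monodromy has perfect Lie algebra. Then, at all but finitely many closed points of degree at most $d$, the Galois image is open in the image of the arithmetic fundamental group.

This applies to $E|_{X'}$. Let $s$ be a point with open image, put $k=\mathbb Q(s)$, and let $H\subset\mathrm{GL}(V)$ be the Zariski closure of the Galois image. By Proposition 6.1, $H^0\supset\hat G$.

**The algebraic classes.** Let $\mathcal Z_n\subset H_B(M_s)^{\otimes n}$ be the $\mathbb Q$-space of classes of algebraic cycles over $\bar k$. Theorem 5.1 gives $\dim\mathcal Z_n\ge a_n$. On the other hand,
$$\mathcal Z_n\otimes\overline{\mathbb Q}_\ell\subset(V^{\otimes n})^{H^0}\subset(V^{\otimes n})^{\hat G},$$
and the last space has dimension $a_n$. Hence
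$$\mathcal Z_n\otimes\overline{\mathbb Q}_\ell=(V^{\otimes n})^{H^0}=(V^{\otimes n})^{\hat G}\qquad\text{for all }n.\tag{4}$$

**Part 1.** The group $H^0$ acts irreducibly on $V$, so it is reductive. By (4), it preserves the invariant bilinear form and has the same tensor invariants as $\hat G$. Thus $H^0=\hat G$.

Since $\hat G$ has trivial centre and no outer automorphisms, $H\subset\mathbb G_m\times\hat G$. Let $\psi$ be the resulting Galois character with values in $\mathbb G_m$. In all four types $a_2=a_3=1$. Galois acts on the rational lines $\mathcal Z_2$ and $\mathcal Z_3$ through finite quotients, by $\psi^2$ and $\psi^3$. Both therefore take values in $\{\pm1\}$, and so does $\psi$.

Let $M$ be the twist of $M_s$ by the Artin motive of $\psi$. It satisfies part 1.

**Part 2.** By (4), the Galois-invariant classes in $H_\ell(M)^{\otimes n}$, over any finite extension of $k$, are spanned by algebraic classes. These classes are fixed by the whole Galois group of $k$. By averaging, they are represented by cycles over $k$.

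The self-duality in Theorem 5.1 also gives a nonzero algebraic class in $(M^\vee)^{\otimes2}$ over $\bar k$. This class is $\hat G$-invariant, so it too is defined over $k$. Together with $\mathcal Z_2$, it gives $M\cong M^\vee$ as homological motives over $k$.

Every object of $\langle M\rangle$ is therefore a summand of a sum of tensor powers of $M$. It follows that
$$\operatorname{Hom}(P,P')\otimes\overline{\mathbb Q}_\ell=\operatorname{Hom}_{\hat G}\bigl(H_\ell(P)\otimes\overline{\mathbb Q}_\ell,\ H_\ell(P')\otimes\overline{\mathbb Q}_\ell\bigr)\tag{5}$$
for all $P,P'\in\langle M\rangle$. This proves part 2.

**Part 3.** A morphism $u:P\to P'$ is numerically trivial if $\operatorname{tr}(vu)=0$ for all $v:P'\to P$. The trace pairing is nondegenerate for representations of a reductive group. So (5) shows that such a $u$ is homologically trivial.

By (5), all endomorphism algebras in $\langle M\rangle$ are semisimple. Hence $\langle M\rangle$ is semisimple abelian [Ja], and it is Tannakian with fibre functor $H_B$. Its group $G_M$ is reductive and, by (5), has the same tensor invariants as $\hat G$. Therefore $G_M\otimes\overline{\mathbb Q}_\ell=\hat G$.

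**Infinitely many motives.** Fix a rational point $s_0$ as above. Apply [CT] to the direct sum of $E$ and the geometrically constant sheaf $H_\ell(M_{s_0})$. Its arithmetic monodromy group contains $\hat G\times\hat G$. So $M_s$ and $M_{s_0}$ become isomorphic over $\overline{\mathbb Q}$ for only finitely many rational $s$.

**The Hodge conjecture.** The generic motive spreads out to a polarizable variation of Hodge structure on an open subset of $X(\mathbb C)$. Its fibre at a transcendental point $s$ is $H_B(M_s)$. By Proposition 6.1, its connected monodromy group contains $\hat G$.

For $s$ outside a countable set, every Hodge tensor is fixed by the connected monodromy group [D2, 7.5]. The space of Hodge classes in $H_B(M_s)^{\otimes n}$ then has dimension at most $a_n$. By Theorem 5.1, it consists of algebraic classes. ∎

## 8. Proof of Theorem B

Let $\Sigma$ be the Fano surface of lines on a smooth cubic threefold. It has Euler characteristic $27$ and embeds in its five-dimensional Albanese variety $J$ [CG]. We use two results.

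* **[KLM, Main theorem].** Take a versal family of cubic threefolds and a rank one local system $L$ of finite order on its family of Fano surfaces. If the order of $L$ on a general fibre is large enough, then $H^2(\Sigma,L)$ has connected monodromy group $E_6$, acting irreducibly in dimension $27$.
* **[Kr, Theorem 2].** Consider the Tannaka group of the perverse sheaf $\delta=\mathbb C_\Sigma[2]$ for convolution on $J$. The derived group of its identity component is $E_6$, acting irreducibly in dimension $27$.

Choose such a family over a number field, with $L$ of large order $n$ and induced from the Albanese varieties. This is possible after an étale base change. By Hilbert irreducibility for $\ell$-adic representations [Se2, §10.6], there is a member $\Sigma$ over a number field $k$ whose Galois monodromy group contains $E_6$.

Let $\Sigma'\to\Sigma$ be the cyclic cover defined by $L$. Let $M$ be the summand of $h^2(\Sigma')(1)$, with coefficients in $\mathbb Q(\zeta_n)$, whose cohomology is $H^2(\Sigma,L)(1)$. The standard conjectures are known for powers of a surface in characteristic zero [Kl]. So homological and numerical equivalence agree on $\langle M\rangle$, and $G_M\supset E_6$ over every finite extension of $k$.

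The stabilizer in $\mathrm{GL}_{27}$ of a nonzero $E_6$-invariant cubic tensor is the simply connected group $E_6$. It therefore suffices to find a nonzero algebraic class in $M^{\otimes3}$. We may do this over $\mathbb C$, and then enlarge $k$.

By Krämer's theorem, $\delta*\delta*\delta$ has a one-dimensional constituent. Such a constituent is a skyscraper sheaf $\delta_a$ [KW, Proposition 10.1]. By the decomposition theorem, $\delta_a$ is a direct summand of $R\mu_*\mathbb C[6]$, where $\mu:\Sigma^3\to J$ is the sum map. Tensoring with $L$ and taking cohomology gives a nonzero class
$$c\in H^6(\Sigma^3,L^{\boxtimes3})$$
supported on $\mu^{-1}(a)$.

Since $L$ is nontrivial and $\dim H^2(\Sigma,L)$ equals the Euler characteristic $27$, the other groups $H^i(\Sigma,L)$ vanish. So $c\in H^2(\Sigma,L)^{\otimes3}$.

The fibre $\mu^{-1}(a)$ embeds in $\Sigma^2$. It is a proper subset: otherwise $\Sigma+\Sigma$ would be a surface, and $\Sigma$ would be a translate of an abelian surface. Thus the fibre has codimension at least $3$ in $\Sigma^3$.

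The pullback of $c$ to $\Sigma'^3$ is therefore a nonzero class of degree $6$ supported in codimension at least $3$. Such a class is a linear combination of cycle classes. One of these cycle classes has nonzero projection to $M^{\otimes3}$. ∎
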